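\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}
\let\mathcal\mathscr

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\bM{{\bf M}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\g{\mathfrak{g}}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\isom{\simeq}
\def\moins{\smallsetminus}
\def\tY{\widetilde Y}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\newtheorem{lemm}{Lemma}[section]
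\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem*{conj}{Conjecture}

\begin{document}
\title[Fano threefolds of degree 10]{Prime Fano threefolds of degree 10 and the Andreotti--Mayer locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction: two conjectures about Fano threefolds of degree $10$}

Two families of smooth complex Fano threefolds with Picard number $1$ have intermediate Jacobians of dimension $10$. One consists of the quartic double solids. The other is the family $\cX_{10}$ of threefolds of index $1$ and degree $10$, also called Gushel--Mukai threefolds. Tyurin proposed a link between them \cite{Ty}.

\begin{conj}[Tyurin, 1979]
A general member of $\cX_{10}$ has a quartic double solid among its birational models.
\end{conj}

Debarre, Iliev, and Manivel disproved this in \cite{DIM1}. They showed that the period map $\wp$ of $\cX_{10}$ has a $20$-dimensional image in $\cA_{10}$, whereas quartic double solids have $19$ moduli. Such a count says nothing about special members of $\cX_{10}$. They also constructed two proper surfaces in a general fiber of $\wp$, by means of conic and line transformations.

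\begin{conj}[Debarre--Iliev--Manivel, 2008]
A general fiber of $\wp$ contains nothing besides these two surfaces.
\end{conj}

They named the unknown properness of $\wp$ as the main obstacle. In \cite[\S8]{DIM2}, they further conjectured that for $X$ general, the singular locus of the theta divisor $\Theta$ of $J(X)$ has dimension $4$, with a single component of that dimension, which is a sum of two surfaces.

Debarre and Kuznetsov attached to each $X$ in $\cX_{10}$ a Lagrangian subspace $A\subset\wedge^3\C^6$ without decomposable vectors. They proved in \cite[Theorem 1.2]{DK5} that $\wp$ factors as
$$\bM_{10}\longrightarrow \bM/r\stackrel{\bar\wp}{\longrightarrow}\cA_{10}.$$
Here $\bM_{10}$ is the coarse moduli space of all members of $\cX_{10}$, including Gushel's double covers, $\bM$ is the moduli space of these Lagrangians, and $r$ is the duality $A\mapsto A^\perp$. The first map is proper, and $\bar\wp$ has finite fibers. Both conjectures have analogues in which $J(X)$ is replaced by a component of the derived category of $X$; for these, see \cite{Zh}, \cite{BP}, and \cite{JLLZ}.

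\medskip
We determine the structure of $\wp$, and of its image, at every point. Let $\cN_4\subset\cA_{10}$ be the Andreotti--Mayer locus $\{\dim\Sing(\Theta)\ge4\}$, with its reduced structure.

\begin{theo}\label{main}
The morphism $\bar\wp$ is an isomorphism from $\bM/r$ onto a Zariski open subset of $\cN_4$.
\end{theo}

Thus the image of $\wp$ is locally closed and normal, and $\wp$ is proper over it. Each fiber is the union of the two surfaces attached to $A$ and $A^\perp$. Moreover, the condition $\dim\Sing(\Theta)\ge4$ solves the Schottky problem for $\cX_{10}$ near every $J(X)$. Openness gives the strongest negative answer to Tyurin's conjecture.

\begin{coro}\label{tyurin}
No member $X$ of $\cX_{10}$ is birational to a smooth quartic double solid. More precisely, $J(X)$ is never a limit of intermediate Jacobians of quartic double solids, nor a limit of Prym varieties.
\end{coro}

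These statements follow from a complete description of $\Sing(\Theta)$.

\begin{theo}\label{sing}
Let $X$ be any member of $\cX_{10}$. The singular locus of $\Theta$ is the union of an irreducible fourfold $S$ and a finite set of ordinary double points.

The fourfold $S$ is the sum of Abel--Jacobi images of the two double EPW surfaces of $X$. The tangent cones to $\Theta$ at general points of $S$ are quadrics of rank $6$, and they span a vector space of dimension $35$. The isolated singular points are vanishing thetanulls, and there are none for $X$ general.
\end{theo}

We do not describe the boundary of the image of $\wp$ in $\cA_{10}$.

\medskip
In the proof, we view $J(X)$ as the intermediate Jacobian of a Gushel--Mukai fivefold (\S\ref{five}), and this fivefold as a hyperplane section of various sixfolds (\S\ref{six}). Certain Hodge classes on a sixfold define normal functions with values in $\Theta$, and the gradient of the theta function along them vanishes everywhere or nowhere (\S\ref{normal}). By comparing two degrees, both equal to $396288$, we find that these classes account for all vanishing thetanulls (\S\ref{nulls}). It follows that the normal functions sweep out $\Theta$, and the study of $\Sing(\Theta)$ becomes largely a question about lattices (\S\ref{secS} and \S\ref{secsing}).

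The use of the heat equation goes back to Andreotti and Mayer \cite{AM}. Voisin \cite{V} and Debarre \cite{D} used the singularities of $\Theta$ to study the Torelli problem for quartic double solids. The idea that characteristic classes select points of the theta torsor, with a quadratic degree formula, comes from \cite{Wi} and \cite{HS}; we prove directly what we need. The Noether--Lefschetz count follows the method of \cite{MP} and \cite{LZ}.

\section{Notation}

$\bullet$ $V_k$ is a complex vector space of dimension $k$. We set $V_{10}=\wedge^2V_5$ and $G=G(2,V_5)\subset\P(V_{10})$, with Schubert classes $\sigma_1,\sigma_2,\sigma_3,\sigma_{21}$, etc. For $e\in V_5$, the Pl\"ucker quadric $w\mapsto e\wedge w\wedge w$ is denoted by $\Pf_e$.

$\bullet$ $\omega$ is the symplectic form on $\wedge^3V_6$, and $\LG$ is its Lagrangian Grassmannian, of dimension $55$. The Lagrangians that contain a decomposable vector form an irreducible hypersurface $\Sigma$, of degree $\deg G(3,V_6)=42$. We set $\LG^0=\LG\moins\Sigma$, so that $\bM=\LG^0/\PGL(V_6)$.

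$\bullet$ $\g$ is the Lie algebra of $\PGL(V_6)$. The quadrics $q_\xi(a)=\omega(\xi a,a)$, for $\xi\in\g$, generate the ideal of $G(3,V_6)$. Their restrictions to $A$ form a subspace $N_A\subset\Sym^2A^\vee=T_{\LG,A}$, which is the tangent space to the orbit of $A$.

$\bullet$ For nonzero $v\in V_6$ and $\phi\in V_6^\vee$, we set
$$K_v(A)=A\cap(v\wedge\wedge^2V_6),\qquad K_\phi(A)=A\cap\wedge^3\Ker(\phi).$$

$\bullet$ $Y_A\subset\P(V_6)$ is the EPW {\em surface} $\{\dim K_v(A)\ge2\}$, and $Y_{A^\perp}\subset\P(V_6^\vee)$ is the surface $\{\dim K_\phi(A)\ge2\}$.

\section{The fivefolds $X_Q$}\label{five}

\subsection{Lagrangian subspaces}\label{known}
We use the following known facts, for $A\in\LG^0$.
\begin{itemize}
\item[(L1)] $Y_A$ is a normal integral surface that spans $\P(V_6)$. Its canonical class is ample and $H^1(\cO_{Y_A})=0$. One has $\dim K_v(A)\le3$, with equality exactly at the singular points of $Y_A$; there are none for $A$ general \cite[Theorem B.2]{DK1}, \cite[Appendix B]{DK2}. There is a canonical integral double cover $\tY_A\to Y_A$, \'etale over the smooth locus \cite[Theorem 5.2]{DK3}.
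\item[(L2)] $\bM_{10}$ is the quotient by $\PGL(V_6)$ of the variety of pairs $(A,\phi)$ with $\phi\in Y_{A^\perp}$ \cite[Theorem 5.15]{DK4}. If $\dim K_\phi(A)=2$, the corresponding threefold is defined in $\P(A/K_\phi(A))$ by the quadrics $q_{v\otimes\phi}$, for $v\in V_6$ \cite[Theorem 3.6]{DK1}.
\item[(L3)] All Gushel--Mukai threefolds and fivefolds with Lagrangian $A$ or $A^\perp$ have the same principally polarized intermediate Jacobian $J_A$ \cite[Theorem 1.1]{DK5}.
\item[(L4)] The local period map $A\mapsto J_A$ has rank $20$ everywhere, and $J_A$ is simple for $A$ very general \cite[Theorem 7.1, Corollary 7.5]{DIM1}.
\end{itemize}

\begin{lemm}\label{ring}
{\rm(a)} For $A\in\LG^0$, the algebra $R=\Sym A^\vee/(N_A)$ is Gorenstein, with Hilbert function $(1,10,20,10,1)$.

{\rm(b)} If the scheme $\P(A)\cap G(3,V_6)$ has length at most $2$, the map $\g\to N_A$ is bijective.
\end{lemm}

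\begin{proof}
The coordinate ring of $G(3,V_6)$ is Gorenstein of dimension $10$, with $h$-vector $(1,10,20,10,1)$. The algebra $R$ is its quotient by a regular sequence of linear forms. This gives (a).

For (b), choose a general $V_{11}\supset A$. The scheme $\Gamma=\P(V_{11})\cap G(3,V_6)$ is finite and arithmetically Gorenstein. It spans $\P(V_{11})$, and no nonzero $q_\xi$ vanishes on $V_{11}$. If $q_\xi$ vanishes on $A$, then $q_\xi\vert_{V_{11}}=ll'$, where $l$ is an equation of $A$. The linear form $l'$ vanishes on the scheme residual to $\Gamma\cap\P(A)$. As $\Gamma\cap\P(A)$ imposes independent conditions on quadrics, the Cayley--Bacharach theorem \cite{DGO} shows that $l'$ vanishes on $\Gamma$. Hence $l'=0$ and $\xi=0$.
\end{proof}

\subsection{Charts}\label{charts}
Write $V_6=\C v_0\oplus V_5$ and identify $\wedge^3V_5$ with $V_{10}^\vee$. The Lagrangians transverse to $\wedge^3V_5$ are the graphs
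$$A_Q=\{v_0\wedge w+Q(w,\cdot)\mid w\in V_{10}\},\qquad Q\in\cU=\Sym^2V_{10}^\vee.$$
We call $\cU$ a {\em chart} and identify $A_Q$ with $V_{10}$. Set $X_Q=G\cap\{Q=0\}$.

The vector $(v_0+e)\wedge w$ lies in $A_Q$ if and only if $w\in\Ker(Q-\Pf_e)$. Therefore $\P(A_Q)\cap G(3,V_6)$ is isomorphic to the singular scheme of $X_Q$. Over $\cU^0=\cU\moins\Sigma$, the variety $X_Q$ is a smooth Gushel--Mukai fivefold with Lagrangian $A_Q$.

The equation $d$ of $\Sigma$ in $\cU$ is homogeneous of degree $5\cdot42=210$. Indeed, $d$ comes from an $\SL(V_6)$-invariant of degree $42$ in the minors of $Q$, and the one-parameter subgroup that rescales $Q$ gives the $k\times k$ minors a weight proportional to $k-5$.

We say that $Q$ is {\em mild} if the singularities of $X_Q$ consist of one node, two nodes, or one $A_2$ point. The chart then induces a versal deformation of these singularities. The points of $\Sigma$ that are not mild have codimension at least $3$ in $\cU$.\footnote{A singular point of corank $\ge2$ occurs in codimension $4$. Two singular points on a line of $G$, or a corank-$1$ point whose kernel is tangent to such a line, occur in codimension $\ge3$. The remaining $Q$ with two singular points or a corank-$1$ point form two irreducible families of codimension $\ge2$. Their general members are mild by Bertini's theorem, since the relevant linear system contains all products of two linear forms vanishing on the corresponding length-$2$ subscheme.}

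\subsection{The differential of the period map}
Let $Q\in\cU^0$. For $j\in\{0,1\}$, the pole order filtration gives an exact sequence
$$0\to\Omega^4_G(\log X_Q)(-j)\to\Omega^4_G(2-j)\to\Omega^5_G(4-j)\vert_{X_Q}\to\cO_{X_Q}(1-j)\to0.$$
The two middle terms are acyclic, by Bott's theorem and Serre duality (see the proof of \cite[Proposition 3.3]{DIM1}). Hence
\begin{equation}\label{bott}
H^0(G,\cO_G(1-j))\isom H^2(G,\Omega^4_G(\log X_Q)(-j)).
\end{equation}
Let $\Omega_0$ be a generator of $\omega_G(5)$. The case $j=0$ says that
$$n\longmapsto\alpha_n=\Res(n\,\Omega_0/Q^3)$$
is an isomorphism $V_{10}^\vee\isom H^{3,2}(X_Q)$. We use it to identify the tangent space at the origin of $J(X_Q)$ with $A=A_Q$.

\begin{prop}\label{conormal}
The differential of the period map at $Q\in\cU^0$ sends $\dot Q$ to the form $(n,n')\mapsto\Phi(\dot Qnn')$, where $\Phi$ generates $R_4^\vee$. The conormal space to its image is $N_A$.

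If an irreducible family of singular points of theta divisors dominates $\cU^0$, the Hessian of the theta function at each of these points lies in $N_A$.
\end{prop}

\begin{proof}
The derivative of $\alpha_n$ in the direction $\dot Q$ is $-3\Res(\dot Qn\,\Omega_0/Q^4)$. Its cup product with $\alpha_{n'}$ is symmetric in $n$ and $n'$, so it only depends on the quartic $\dot Qnn'$. It vanishes for $\dot Q\in N_A$ by (L3), and is not identically zero by (L4). The pairing on $R_2$ is perfect, whence the first two statements.

For the last one, differentiate the theta function along a local section of the family through a general point, and apply the heat equation. The other points follow by continuity.
\end{proof}

\section{The sixfolds $M_Q$}\label{six}

\subsection{Periods}\label{periods}
Let $\pi:M_Q\to G$ be the double cover $y^2=Q$, with involution $\iota$. It lies in the cone over $G$ in $\P^{10}$. Let $\Lambda$ be the anti-invariant part of $H^6(M_Q,\Z)$, with the {\em opposite} of the intersection form. We have $\Lambda\isom E_8^{2}\oplus U^{2}\oplus A_1^{2}$ \cite[\S3]{DK2}. We call $\lambda^2$ the {\em norm} of $\lambda\in\Lambda^\vee$.

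The three nonzero classes in $\Lambda^\vee/\Lambda$ are given by
$$2\lambda\equiv\pi^*\sigma_3,\qquad 2\lambda\equiv\pi^*\sigma_{21},\qquad 2\lambda\equiv\pi^*(\sigma_3+\sigma_{21})\pmod 2.$$
Their norms are respectively $\frac12$, $\frac12$, and $1$ modulo $2$. Vectors in the last class are called {\em odd}.

By \cite[Theorem 5.1]{DK2} and \cite[Theorem 1.3]{OG}, the period point of $M_Q$ only depends on $A_Q$, and it defines an open embedding of $\bM$ into the quotient of the period domain by the stable orthogonal group of $\Lambda$. By the same theorems,
\begin{equation}\label{excl}
\hbox{a smooth $M_Q$ has no Hodge vector in $\Lambda^\vee$ of norm $\tfrac12$, $1$, or $2$.}
\end{equation}
Fix a class in $\Lambda^\vee/\Lambda$ and a norm $\frac52$, $3$, or $5$. By the open embedding and Eichler's criterion, the corresponding pairs $\pm\lambda$ form one monodromy orbit. The variety of all $(Q,\pm\lambda)$, with $Q\in\cU^0$ and $\lambda$ a Hodge vector of this type, is therefore irreducible.

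Set $\Omega=dy\wedge\Omega_0$. By (\ref{bott}) with $j=1$, the class
$$\psi=\Res\bigl(\Omega/(y^2-Q)^3\bigr)$$
generates $H^{4,2}(M_Q)$. The Hodge locus of $\lambda$ is the zero locus of $\Psi_\lambda=\lambda\cdot\psi$. We set
$$b_\lambda=d\Psi_\lambda\in\Sym^2V_{10}.$$
When $\lambda$ is a Hodge vector, $b_\lambda$ annihilates $N_A$.

\subsection{Singular sixfolds}
Near a mild point, the vanishing cycles of $M_Q$ form a root system of type $A_1$, $A_1^2$, or $A_2$ in $\Lambda$. Let $\widetilde\cU$ be the local cover of $\cU$ whose group is its Weyl group. It is smooth, its Jacobian is $\sqrt d$ up to a unit, and the variation of Hodge structure extends to it. Hodge vectors at mild points refer to this extension. Near points of $\cU^0$, we set $\widetilde\cU=\cU$.

\begin{prop}\label{subm}
The class $\psi$ is holomorphic and nowhere zero on $\widetilde\cU$, and the period map is a submersion on $\widetilde\cU$. There are no Hodge vectors of norm $\frac12$ or $1$ at mild points.
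\end{prop}

\begin{proof}
Near a point with one node, the periods of $\psi$ are holomorphic functions of $Q$ and $\sqrt d$, since the local exponent is $\frac72-3$. By Hartogs' theorem, $\psi$ is holomorphic on every $\widetilde\cU$.

The $20$-dimensional quadric in $\P(\Lambda\otimes\C)$ has canonical bundle $\cO(-20)$. This gives a $20$-form $\eta$ on its cone, homogeneous of degree $20$. Contract a constant volume form on $\cU$ with a basis of the vector fields from $\g$, and call the resulting $20$-form $\eta'$. By Lemma \ref{ring}(b), $\eta'/\sqrt d$ is holomorphic and nowhere zero on $\widetilde\cU$. The period map is constant on orbits, so
$$\psi^*\eta=j\,\eta'/\sqrt d,$$
where $j^2$ is a single-valued holomorphic function, which extends to $\cU$.

Under rescaling of $Q$, the class $\psi$ has degree $-\frac52$. Hence $\psi^*\eta$ has degree $-50$, and $\eta'/\sqrt d$ has degree $55-105=-50$. Thus $j^2$ is constant. It is nonzero because the period map is dominant. This proves the first statement.

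By (\ref{excl}), the Hodge locus of a vector $\lambda$ of norm $\frac12$ or $1$ would be a component of the discriminant. Then $\lambda$ would be proportional to a vanishing cycle $\delta$, so $\lambda=\pm\delta/2$. But all vanishing cycles are conjugate, and two of them have product $1$, as one sees at an $A_2$ point. Hence $\delta/2\notin\Lambda^\vee$.
\end{proof}

In particular, the functions $\Psi_\lambda$ attached to linearly independent Hodge vectors have linearly independent differentials.

\subsection{Hodge vectors of norm $5/2$}\label{cycles}
Let $Q\in\cU^0$ and $A=A_Q$. If $v=v_0+e$ and $\Ker(\phi)=V_4\oplus\C(v_0+e')$, with $V_4\subset V_5$, then
\begin{equation}\label{kernels}
K_v(A)=\Ker(Q-\Pf_e),\qquad K_\phi(A)=\Ker\bigl((Q-\Pf_{e'})\vert_{\wedge^2V_4}\bigr).
\end{equation}

Assume $\dim K_v(A)=3$. The quadric $y^2=Q-\Pf_e$ has rank $8$, and its vertex does not meet $M_Q$. Projection from the vertex is a morphism of degree $5$ from $M_Q$ onto a smooth $6$-dimensional quadric. Let $Z$ be the pull-back of the class of one ruling, and set $\lambda_v=\frac12(Z-\iota Z)$.

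Assume $\dim K_\phi(A)=3$. The quadric $y^2=Q-\Pf_{e'}$ has rank $4$ on $\C\oplus\wedge^2V_4$. A $\P^4$ in one of its rulings meets $M_Q$ along a quadric threefold $Z^*$. Set $\lambda_\phi=\frac12(Z^*-\iota Z^*)$. We have
\begin{equation}\label{sums}
Z+\iota Z=\pi^*(\sigma_3+2\sigma_{21}),\qquad Z^*+\iota Z^*=\pi^*\sigma_{21}.
\end{equation}

\begin{lemm}\label{fivehalf}
{\rm(a)} The vectors $\lambda_v$ and $\lambda_\phi$ have norm $\frac52$. If $\P(V_5)$ contains no singular point of $Y_A$, every Hodge vector of norm $\frac52$ is of one of these two types.

{\rm(b)} The tensors $b_{\lambda_v}$ and $b_{\lambda_\phi}$ are nondegenerate elements of $\Sym^2K_v(A)$ and $\Sym^2K_\phi(A)$ respectively.

{\rm(c)} If $\phi(v)\ne0$, there are $A\in\LG^0$ with $\dim K_v(A)=\dim K_\phi(A)=3$. For these, $\lambda_v\cdot\lambda_\phi=0$.
\end{lemm}

\begin{proof}
We begin with (c). Choose a general $3$-dimensional $K\subset\wedge^3\Ker(\phi)$ and a general quadratic form of rank $4$ on $K^\perp\subset\wedge^2\Ker(\phi)$. Its graph over $v\wedge K^\perp$ defines a Lagrangian $A\supset K$ with the required intersections. There are no decomposable vectors in $K$. Any other decomposable vector in $A$ would give a singular point of the quadric section of $G(2,\Ker(\phi))\cap\P(K^\perp)$, but this surface is smooth by Bertini's theorem.

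Since $e-e'\notin V_4$, the form $y^2-Q+\Pf_e$ restricts on the span of $Z^*$ to a nonzero multiple of the Pl\"ucker equation of $G(2,V_4)$. So $Z^*$ projects onto a linear section of the $6$-dimensional quadric. It has the same degree on both rulings, and this proves (c).

The difference of the rulings has square $-2$, so $(Z-\iota Z)^2=-10$. Let $h$ be the hyperplane class and let $\cT$ be the tautological subbundle on $G$. The normal bundle of $Z^*$ has total Chern class $c(\cT^\vee)(1+h)^2/(1+2h)$. Hence $(Z^*)^2=-2$, and (\ref{sums}) gives $(Z^*-\iota Z^*)^2=-10$.

By (\ref{sums}), the two constructions give vectors in different classes modulo $\Lambda$. Each is available along a hypersurface of $\cU^0$: it imposes $6$ conditions, $v$ and $\phi$ depend on $5$ parameters, and there are finitely many choices for a given $A$. By \S\ref{periods}, they give the general Hodge vector of norm $\frac52$ in each class. The others are obtained by passing to the limit. This proves (a).

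The vector $\lambda_v$ remains Hodge as long as $Q-\Pf_e$ has corank $3$. Hence $b_{\lambda_v}$ annihilates the forms that vanish on $K_v(A)$, that is, it lies in $\Sym^2K_v(A)$. It is nonzero by Proposition \ref{subm}. Suppose it is a product $ww'$. Since it annihilates the Pl\"ucker quadrics, $w\wedge w'=0$. As $w$ has rank $4$, the vector $w'$ is not proportional to $w$ and lies in the same $\wedge^2\C^4$. The pencil $\langle w,w'\rangle$ then contains a decomposable vector, which is absurd. The argument for $\lambda_\phi$ is the same, because the $q_\xi$ restrict on $\wedge^3\Ker(\phi)$ to the Pl\"ucker quadrics.
\end{proof}

\subsection{Hodge vectors of norm $3$}
Let $V_2\subset V_5$ and $V_7=V_2\wedge V_5$. The Schubert variety $G\cap\P(V_7)$ has class $\sigma_2$ and is a cone over $\P^1\times\P^2$. Let $Q$ be general among the forms whose restriction to $V_7$ has rank $3$. Then $X_Q$ is smooth by Bertini's theorem: the base locus is singular only along a curve, and a singularity of $X_Q$ at a point of this curve imposes two conditions.

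A general $\P^5$ in the rank-$4$ quadric $y^2=Q\vert_{V_7}$ meets $M_Q$ along a threefold $T\isom\P^1\times\P^2$. We have $T+\iota T=\pi^*(\sigma_3+\sigma_{21})$.

\begin{lemm}\label{three}
The vector $\frac12(T-\iota T)$ has norm $3$. Up to adding a Pl\"ucker quadric to $Q$, a general Hodge vector of norm $3$ is of this form.
\end{lemm}

\begin{proof}
Let $h_1$ and $h_2$ be the hyperplane classes of $\P^1$ and $\P^2$. The normal bundle of $T$ has total Chern class
$$\frac{(1+h_1)^3(1+h_2)^2(1+h_1+h_2)}{(1-(h_1-h_2)^2)(1+2h_1+2h_2)}.$$
This gives $T^2=-2$ and $(T-\iota T)^2=4T^2-4=-12$.

The Lagrangians obtained are the general ones that meet some $\wedge^2V_3\wedge V_6$ in dimension $4$; here $V_3=\C v_0\oplus V_2$. They form a hypersurface \cite[\S3]{IKKR}. We conclude by \S\ref{periods}.
\end{proof}

\section{Normal functions with values in the theta divisor}\label{normal}

\subsection{The theta torsor}\label{torsor}
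The theta divisor of a principally polarized abelian variety $J$ lies canonically in a $J$-torsor $P$. The points of $P$ are the pairs $(z,\kappa)$, where $z\in J$ and $\kappa$ is a quadratic refinement of the intersection form modulo $2$, taken modulo the diagonal action of $J[2]$. The {\em double} of $(z,\kappa)$ is $2z\in J$. The points with double $0$ are the {\em characteristics}. Each even characteristic $p$ has a thetanull $\theta_p$, whose vanishing means $p\in\Theta$. From now on, $\Theta\subset P$ also denotes the family of theta divisors over $\cU^0$.

Near a point where $X_Q$ has one node, we choose a period matrix $\tau$ such that $e^{2\pi i\tau_{11}}$ is a local equation of $\Sigma$ and the other entries are holomorphic. Let $\eps_1$ be the first basis vector of $\C^{10}$. We can write $P=\C^{10}/(\Z^{10}+\tau\Z^{10})$, with doubling map $z\mapsto2z-\tau_{11}\eps_1$. The divisor $\Theta$ is then defined by
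\begin{equation}\label{local}
\vartheta(z)=\sum_{n\in\Z^{10}}\exp\bigl(\pi i({}^tn\tau n-n_1\tau_{11})+2\pi i\,{}^tnz\bigr),
\end{equation}
which is holomorphic across $\Sigma$. The forms $dz_i$ are a frame of the canonical extension of the Hodge bundle.

\subsection{The sections $u_\lambda$}
For $Q'\in\cU$ and $m\in V_{10}^\vee$, the section of $M=M_{Q'}$ by the hyperplane $y=m$ is the fivefold $X_m=X_{Q'-m^2}$. We set
$$C(Q')=\{m\in V_{10}^\vee\mid Q'-m^2\in\cU^0\}.$$
The $A_{Q'-m^2}$ are the Lagrangians in the chart that meet $A_{Q'}$ in codimension at most $1$. At $m\ne0$, their tangent space in $\cU$ is $m\cdot V_{10}^\vee$.

Assume that $M$ is smooth. Any $\mu\in\Lambda$ lifts to a class $\gamma\in H_6(M\moins X_m,\Z)$, unique up to the tube over a $5$-cycle of $X_m$. The linear form
\begin{equation}\label{nu}
\nu_\gamma:n\longmapsto\frac{\pm1}{2\pi i}\int_\gamma\Res_M\frac{n\,\Omega}{(y^2-Q')^3(y-m)}
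\end{equation}
therefore defines a point $\nu_\mu(m)$ of $J(X_m)$. The integrand is a lift of $\pm\alpha_n$ to $F^4H^6(M\moins X_m)$. Thus, with the right sign, $\nu_\mu$ is the usual normal function of $\mu$ whenever $\mu$ is a Hodge class. Applying $\iota$ gives $\nu_\mu(-m)=-\nu_\mu(m)$.

Now fix $Q=Q'-m^2$ and let $m$ and $Q'$ vary. After a translation in $y$, the denominator in (\ref{nu}) becomes $(y^2+2my-Q)^3y$. Differentiation cancels the factor $y$, and we obtain
\begin{equation}\label{dnu}
d\nu_\mu(\dot m)=c\,b_\mu(\dot m,\cdot)
\end{equation}
for a universal constant $c\ne0$. At $m=0$, this is also the derivative with $Q'$ fixed.

By a {\em pencil} we mean a Lefschetz pencil $m=m_0+tm_1$ of hyperplane sections of $M$ whose member at infinity is smooth. The variety $M$, the base locus, and a smooth member have Euler characteristics $32$, $28$, and $-12$ \cite[Proposition 3.1]{DK2}. So there are $84$ singular members. Their vanishing cycles are conjugate and generate $H_5(X_m,\Z)$. In particular, they are primitive, and $J[2]$ has no nonzero section over $C(Q')$.

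\begin{prop}\label{half}
For each odd $\lambda\in\Lambda^\vee$, there is a unique holomorphic section $u_\lambda$ of $P$ over $C(Q')$ with double $\nu_{2\lambda}$.
\end{prop}

\begin{proof}
Uniqueness was just noted. Choose a pencil, a lift $\gamma$ of $2\lambda$, and a distinguished system of thimbles $\Delta_i$ with boundaries $\beta_i\in H_5(X_m,\Z)$. Define
$$\kappa_\gamma\Bigl(\sum n_i\Delta_i\Bigr)=\sum n_i(1+\gamma\cdot\Delta_i)+\sum_{i<j}n_in_j\,\beta_i\cdot\beta_j\pmod2.$$

Assume $\sum n_i\beta_i=0$. Then $\sum n_i\Delta_i$ closes up to a cycle $a$ in the total space $\cX^0$ of the pencil minus its fiber at infinity. The Seifert form is triangular, so
$$a^2\equiv\sum n_i+\sum_{i<j}n_in_j\,\beta_i\cdot\beta_j\pmod 2.$$
The tangent bundle of $\cX^0$ is stably the pull-back of $T_G-\cO_G(2)$. Its middle Wu class is thus the pull-back of that of $G$, which is $\sigma_3+\sigma_{21}$. Since $\lambda$ is odd, $a^2\equiv\sum n_i\,\gamma\cdot\Delta_i$. Hence $\kappa_\gamma$ descends to a quadratic form on $H_5(X_m,\Z/2)$.

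Set $u_\lambda=(\frac12\nu_\gamma,\kappa_\gamma)$. By the Picard--Lefschetz formulas, the $i$th monodromy adds $\pm\frac12(\gamma\cdot\Delta_i)\beta_i$ to the first entry and $(1+\kappa_\gamma(\beta_i))\langle\cdot,\beta_i\rangle$ to the second. These changes cancel in $P$. The corresponding loops generate the fundamental group of the complement of the dual variety of $M$, so $u_\lambda$ is single-valued.
\end{proof}

The formula shows that $u_\lambda$ depends holomorphically on $Q'$. By uniqueness, $u_\lambda$ is an odd function of $m$, and $u_{\lambda+\mu}=u_\lambda+\nu_\mu$ for $\mu\in\Lambda$. In particular, $p(\lambda)=u_\lambda(0)$ is a characteristic of $J(X_{Q'})$. Over the Hodge locus, which is algebraic \cite{CDK}, the section $u_\lambda$ is algebraic, because its double is an admissible normal function with values in an abelian scheme \cite{Sa}.

\begin{lemm}\label{char}
We have $p(\lambda)=p(\lambda')$ if and only if $\lambda\equiv\lambda'\pmod{2\Lambda^\vee}$. The characteristics $p(\lambda)$ with $\lambda^2=5$ are exactly the even ones, and they form one monodromy orbit over $\cU^0$.
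\end{lemm}

\begin{proof}
Take $m=0$ and a lift $\gamma$ of $\mu\in\Lambda$. The class $\pi_*\gamma$ vanishes in $G$, so it is the tube in $G\moins X_{Q'}$ over a cycle $\beta$. The integrand in (\ref{nu}) is now $\iota$-invariant, and $\pi_*$ doubles tubes. Hence $\nu_\mu(0)=\beta/2$.

If $\nu_\mu(0)=0$, we can choose $\gamma$ with $\pi_*\gamma=0$. Modulo $2$, the class $\gamma$ is then the inverse image of a cycle $\gamma_0$ of $G\moins X_{Q'}$. For a lift $\gamma'$ of any $\mu'\in\Lambda$, we get $\mu\cdot\mu'\equiv\gamma_0\cdot\pi_*\gamma'=0$, since a thin tube misses $\gamma_0$. So the kernel of $\mu\mapsto\nu_\mu(0)$ is contained in $2\Lambda^\vee$. The groups $\Lambda/2\Lambda^\vee$ and $J[2]$ both have order $2^{20}$, so there is equality.

Let $e_1,e_2$ be the standard basis of $A_1^2$. The odd classes modulo $2\Lambda^\vee$ are represented by $\frac12(e_1+e_2)+x$, with $x\in E_8^2\oplus U^2$ taken modulo $2$. Exactly $2^9(2^{10}+1)$ of them satisfy $x^2\equiv0\pmod4$. Each of these contains a vector of norm $5$: we can change $x^2$ by any multiple of $8$ inside a summand $U$, and add $4$ to the norm by adding $e_1$.

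The vectors of norm $5$ give one orbit of characteristics, by \S\ref{periods}. It has at least $2^9(2^{10}+1)$ elements, so it is the set of all even characteristics.
\end{proof}

The thetanulls of an abelian variety cannot all vanish. Hence no even thetanull vanishes identically on $\cU^0$.

\subsection{Degrees on a pencil}
On the base $\P^1$ of a pencil, let $E$ be the canonical extension of the Hodge bundle $H^{3,2}$. Let $\cL$ be the pull-back of the tautological bundle of $\LG$. The Lagrangian at infinity is that of the smooth fourfold $X_{Q'}\cap\{m_1=0\}$, so it lies in $\LG^0$.

\begin{lemm}\label{hodge}
The forms $\alpha_n$ define an isomorphism $\cL^\vee(1)\isom E$. We have $\deg E=12$ and $H^0(E(-2))=\C\alpha_{m}\oplus\C\alpha_{m_1}$.
\end{lemm}

\begin{proof}
At the singular members, the periods of $\alpha_n$ grow at most logarithmically, so $\alpha_n$ is a section of $E$.

At infinity, the hyperplane has equation $t^{-1}(y-m_0)-m_1=0$. The double residue of $n\,\Omega/\bigl((y^2-Q')^3(t^{-1}(y-m_0)-m_1)\bigr)$ is regular there for each $n\in V_{10}^\vee\oplus\C y$. Up to sign, it equals $t\alpha_n$ for $n\in V_{10}^\vee$, and $t\alpha_m$ for $n=y$. The last class is $\iota$-invariant at infinity. It vanishes there, because a smooth hyperplane section of $G$ has no odd cohomology. So $t\alpha_n$ and $t^2\alpha_m$ are regular at infinity.

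The bundle $\cL^\vee$ is generated at infinity by the forms $n$ and $tm$. We obtain an inclusion $\cL^\vee(1)\subset E$, where $\deg\cL^\vee(1)=12$.

On the other hand, $H^0(E\otimes\omega_{\P^1})$ injects into $H^{4,2}$ of the total space of the pencil \cite{Zu}. This space has dimension $2$, with one class coming from $M$ and one from the base locus. So $\deg E-10\le2$, and the inclusion is an equality. The description at infinity gives $H^0(E(-2))$.
\end{proof}

It follows that the $\alpha_n$ form a frame of the extended Hodge bundle at a general point of $\Sigma$, hence at every point with one node.

\begin{prop}\label{degree}
Let $\lambda$ be an odd Hodge vector. Let $k\ge0$ be the multiplicity of $\Theta$ at $u_\lambda(m)$, for $m$ general in a pencil. The Taylor term of degree $k$ of the theta function along $u_\lambda$ is a nonzero section of
$$\Sym^kE\otimes\cO_{\P^1}\bigl(\tfrac12(\lambda^2-9)\bigr).$$
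\end{prop}

\begin{proof}
Let $t$ be a local parameter at a singular member. We can choose $\gamma$ orthogonal to the corresponding thimble, and $\nu_\gamma$ is then holomorphic at $t=0$. Since $u_\lambda$ is single-valued, it has a holomorphic lift $z(t)$ in the coordinates of \S\ref{torsor}. The equation $\vartheta$ therefore extends $u_\lambda^*\cO(\Theta)$ to a line bundle on $\P^1$, for which the leading Taylor term is holomorphic. We compute the degree of this bundle.

The standard metric on $\cO(\Theta)$ is given by
$$\|\theta\|^2=(\det\Im\tau)^{1/2}\exp\bigl(-2\pi\,{}^t\Im z\,(\Im\tau)^{-1}\Im z\bigr)|\theta(z)|^2,$$
where $\theta$ is Riemann's theta function. Its curvature is $\varpi+\frac12c_1(E)$, where $\varpi$ is the semipositive form defined by the polarization in flat real coordinates. We have $\vartheta(z)=\theta(z-\frac12\tau_{11}\eps_1)$. So our local generator has norm $|t|^{1/8}$, up to powers of $|\log|t||$. By the Poincar\'e--Lelong formula, the degree is
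$$\int u_\lambda^*\varpi+\frac{12}2-\frac{84}8.$$

Doubling gives $\int u_\lambda^*\varpi=\frac14\int\nu_{2\lambda}^*\varpi$. In flat real coordinates, $d\nu_{2\lambda}$ is a closed $1$-form with values in the local system $H^5(X_m,{\bf R})$. It represents the class of $2\lambda$ in the Leray spectral sequence, and $\nu_{2\lambda}^*\varpi$ is half of its square. Hence
$$\int\nu_{2\lambda}^*\varpi=\tfrac12(2\lambda)^2.$$
There are no boundary terms in this computation. Indeed, write $\nu_\gamma=\tau a+a'$ with $a,a'$ real. Then $a$ is bounded and $a_1=O(1/|\log|t||)$, so $\oint(a\cdot da'-a'\cdot da)$ tends to $0$ on small circles. The degree is therefore $\frac12\lambda^2+6-\frac{21}2$.
\end{proof}

\begin{coro}\label{grad}
Let $\lambda$ be a Hodge vector of norm $5$ at $Q'\in\cU^0$, and set $p=p(\lambda)$. The section $u_\lambda$ lies in $\Theta$; in particular, $\Psi_\lambda$ divides $\theta_p$. The gradient of the theta function at $u_\lambda(m)$ is $f(m)\,m$, where $f$ vanishes everywhere or nowhere on $C(Q')$. For the even theta function $\theta$ centered at $p$, we have
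\begin{equation}\label{origin}
c\,\Hess_p(\theta)\circ b_\lambda=f(0)\Id,\qquad \frac c2\,f(0)=\frac{\theta_p}{\Psi_\lambda}(Q').
\end{equation}
\end{coro}

\begin{proof}
The degree in Proposition \ref{degree} is $-2$, so $k\ge1$. Assume that the gradient is not identically zero. On a general pencil through any $m_0\in C(Q')$, it is a nonzero element of $H^0(E(-2))$. By Lemma \ref{hodge}, its value at $m_0$ lies in $\langle m_0,m_1\rangle$ for general $m_1$, hence is a multiple of $m_0$. The section is therefore a nonzero multiple of $\alpha_m$. So $f$ is holomorphic and nowhere zero for $m\ne0$, and also at $0$ by Hartogs' theorem.

By (\ref{dnu}), we have $u_\lambda(m)=p+c\,b_\lambda(m,\cdot)+O(m^3)$. The linear term of the gradient gives the first identity. The quadratic term of the equation $\theta(u_\lambda(m))=0$ then reads $d\theta_p(m^2)=\frac c2f(0)\,b_\lambda(m,m)$, which is the second one.
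\end{proof}

\section{Vanishing thetanulls}\label{nulls}

Near a point with one node, $2^{18}$ of the even thetanulls are divisible by $d^{1/8}$, namely those whose characteristic involves $\frac12\tau\eps_1$. We {\em normalize} them by dividing by $d^{1/8}$, and we leave the others unchanged. The normalized thetanulls are holomorphic on $\widetilde\cU$.

\begin{theo}\label{product}
Let $p$ be an even characteristic. Near a point where $X_Q$ is smooth or has one node, the normalized thetanull $\theta_p$ is a unit on $\widetilde\cU$ times $\prod\Psi_\lambda$. The product runs over the pairs $\pm\lambda$ of Hodge vectors at that point with $\lambda^2=5$ and $p(\lambda)=p$.
\end{theo}

\begin{proof}
The product divides $\theta_p$ by Corollary \ref{grad} and Proposition \ref{subm}. We compare degrees on a very general line $L=\{Q'-sm^2\}$ of $\LG$.

\smallskip\noindent{\it Step 1. Zeros of the thetanulls.}
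The double cover $s=t^2$ of $L$ is a pencil. As in \cite{Mu}, the product of the $2^9(2^{10}+1)$ even thetanulls is a modular form of weight $262400$, and it vanishes to order at least $2^{15}$ at each singular member. It is not identically zero. So the normalized thetanulls have a total of
$$262400\cdot12-2^{15}\cdot84=396288$$
zeros on the pencil.

\smallskip\noindent{\it Step 2. Zeros of the periods.}
For $\gamma\in\Lambda^\vee/\Lambda$ and $n>0$, let $a_\gamma(n)$ be the number of zeros on $L$ of the functions $\Psi_\lambda$, for $\lambda\in\gamma$ of norm $2n$. Zeros are counted with multiplicities, and $\lambda$ and $-\lambda$ are counted separately. By Borcherds' theorem \cite[Theorem 4.5]{Bo}, in the form used in \cite[\S4]{MP}, these numbers are the nonconstant Fourier coefficients of a holomorphic modular form $F$ of weight $11$. It has the same representation as the vector-valued theta series $g$ of $A_1^2$, which has weight $1$.

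By (\ref{excl}) and Proposition \ref{subm}, the coefficients of $q^{1/4}$ and $q^{1/2}$ vanish. Moreover $a_0(1)=42$, since at each point of $L\cap\Sigma$ the two vanishing cycles $\pm\delta$ contribute $\frac12$ each. These conditions determine $F$. Indeed, a form with no terms of exponent $<1$ is divisible by the discriminant cusp form, and the quotient has weight $-1$, hence is zero. So the vanishing conditions define a space of dimension at most $1$.

Let $D=q\frac d{dq}-\frac k{12}E_2$ be the Serre derivative in weight $k$. We claim
$$F=-\tfrac5{18}E_{10}\,g+\tfrac53E_8\,Dg-4E_6\,D^2g.$$
The right side multiplies a leading term $q^x$ of $g$ by $-4(x-\frac14)(x-\frac12)$, so it satisfies the vanishing conditions. The components for the zero class and the odd class are as follows.
$$\begin{array}{c|l|l}
&\hbox{zero class}&\hbox{odd class}\\ \hline
g&1+4q+\cdots&q^{1/2}(4+8q^2+\cdots)\\[2pt]
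Dg&-\frac1{12}+\frac{17}3q+\cdots&q^{1/2}(\frac53+8q+\frac{130}3q^2+\cdots)\\[2pt]
D^2g&\frac1{48}+\frac{15}4q+\cdots&q^{1/2}(\frac5{12}+20q+\frac{351}2q^2+\cdots)
\end{array}$$
The Eisenstein series are
\begin{align*}
E_6&=1-504q-16632q^2+\cdots,\\
E_8&=1+480q+61920q^2+\cdots,\\
E_{10}&=1-264q-135432q^2+\cdots.
\end{align*}
The two corresponding components of the right side are thus
$$-\tfrac12+42q+\cdots\qquad\hbox{and}\qquad 2400\,q^{3/2}+396288\,q^{5/2}+\cdots.$$
This proves the claim. Hence the pairs $\pm\lambda$ of norm $5$ give $396288$ zeros on the double cover of $L$.

\smallskip
The two counts agree. Since $L$ meets every hypersurface of $\cU$, the normalized thetanulls have no further zeros.
\end{proof}

\begin{coro}\label{two}
Let $\lambda$ be a Hodge vector of norm $5$ at $Q'\in\cU^0$, and set $p=p(\lambda)$.

{\rm(a)} If $\lambda$ is not the sum of two orthogonal Hodge vectors of norm $\frac52$, then $u_\lambda(m)$ is a smooth point of $\Theta$ for all $m\ne0$, and $p$ is an ordinary double point.

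{\rm(b)} If $\lambda$ is such a sum, then $u_\lambda(m)$ is a singular point of $\Theta$ for all $m$. If moreover $b_\lambda$ is degenerate, then $\Hess_p(\theta)\ne0$.
\end{coro}

\begin{proof}
Let $\tilde\lambda\ne\pm\lambda$ be a Hodge vector of norm $5$ with $p(\tilde\lambda)=p$. By Lemma \ref{char}, the vectors $\lambda'=\frac12(\lambda+\tilde\lambda)$ and $\lambda''=\frac12(\lambda-\tilde\lambda)$ lie in $\Lambda^\vee$. They are orthogonal Hodge vectors, and their norms are positive with sum $5$. The norm $\frac32$ does not occur in $\Lambda^\vee$, so (\ref{excl}) forces both norms to be $\frac52$. Conversely, such a decomposition gives $\tilde\lambda=\lambda'-\lambda''$.

There is no third pair $\pm\hat\lambda$. Otherwise $\frac12(\lambda-\hat\lambda)$ would have norm $\frac52$ and be the sum of two vectors of norm $\frac52$, which is impossible modulo $\Lambda$.

By Theorem \ref{product} and (\ref{origin}), $f(0)$ is a unit on the Hodge locus of $\lambda$ in case (a), and a unit times $\Psi_{\tilde\lambda}$ in case (b). All statements but the last now follow from Corollary \ref{grad}. In case (b), $\Psi_{\tilde\lambda}$ is a local coordinate on the Hodge locus. If $\Hess_p(\theta)$ vanished at $Q'$, differentiating the first identity in (\ref{origin}) would show that $b_\lambda$ is invertible.
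\end{proof}

\section{The fourfold $S$}\label{secS}

\subsection{Construction}\label{constr}
Let $Q\in\cU^0$ and $A=A_Q$. The constructions of \S\ref{cycles} also apply to $X_Q$ when the kernels (\ref{kernels}) have dimension $2$. The two rulings of $Q-\Pf_e$ give classes $Z_x$ of quintic surfaces. The two rulings of $(Q-\Pf_{e'})\vert_{\wedge^2V_4}$ give classes $Z^*_{x^*}$ of quadric surfaces. By \cite[\S\S3--5]{DK3}, the rulings $x$ and $x^*$ are parametrized by dense open subsets of $\tY_A$ and $\tY_{A^\perp}$.

Assume $\phi(v)\ne0$. After rescaling, the class $\xi$ of $v\otimes\phi$ in $\g\isom\mathfrak{sl}(V_6)$ acts by $1$ on $v\wedge\wedge^2V_6$ and by $-1$ on $\wedge^3\Ker(\phi)$. So $q_\xi\vert_A$ has rank $6$, with kernel $K=K_v(A)\oplus K_\phi(A)$.

Consider the Lagrangians $A'$ that meet $A$ in a hyperplane and satisfy $\dim K_v(A')=\dim K_\phi(A')=3$. They are exactly the spaces
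\begin{equation}\label{neighbors}
A'=(A\cap(\xi a)^\perp)\oplus\C\,\xi a,\qquad a\in A\moins K,\quad q_\xi(a)=0.
\end{equation}
Indeed, such a space contains both eigencomponents of $a$. Conversely, $K_v(A')\oplus K_\phi(A')$ meets $A$ in dimension $5$, and we take $a\notin K$ in this intersection. These $A'$ are therefore parametrized by a smooth $4$-dimensional quadric. The equations $q_\xi(a,\cdot)$ of the hyperplanes $A\cap A'$ span $K^\perp\subset A^\vee$.

The data $(A,v,\phi,A')$ form an irreducible variety. For general data, $A'$ lies in $\LG^0$ by Lemma \ref{fivehalf}(c).

\medskip
Let $P'$ be the $J(X_Q)$-torsor of Deligne classes in the cohomology class $\frac12(\sigma_3+\sigma_{21})$. It has a doubling map $W\mapsto2W-\sigma_3-\sigma_{21}$.

\begin{lemm}\label{deligne}
Over $\cU^0$, there is an isomorphism of torsors $P'\isom P$ compatible with doubling. If $W$ is an algebraic cycle on a smooth $M_{Q'}$ with $2W-\pi^*(\sigma_3+\sigma_{21})=2\lambda\in\Lambda$, it sends $W\vert_{X_m}$ to $u_\lambda(m)$.
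\end{lemm}

\begin{proof}
The fiberwise isomorphisms compatible with doubling form a finite \'etale cover of $\cU^0$. Take general $(Q,x,x^*)$ and a general $A'=A_{Q+m^2}$ as in (\ref{neighbors}). The rulings extend to the sixfold $M_{Q+m^2}$. By (\ref{sums}), the cycle $W=Z-Z^*$ corresponds to $\lambda=\lambda_v-\lambda_\phi$. There is a unique isomorphism that sends $Z_x-Z^*_{x^*}$ to $u_\lambda(m)$, and it is compatible with doubling.

This isomorphism does not change when $(\lambda,m)$ is replaced by $(-\lambda,-m)$. For fixed $Q$, the choices of $(x,x^*,A')$ form an irreducible variety. We obtain a rational section of the \'etale cover, hence a section. The second statement follows from the uniqueness in Proposition \ref{half}.
\end{proof}

We identify $P'$ with $P$ and set
$$\chi(x,x^*)=Z_x-Z^*_{x^*}\in P.$$
The total spaces of the families $Y_A$ and $Y_{A^\perp}$ over $\cU^0$ have only transverse singularities of type $\C^3/\pm1$. Their double covers are \'etale in codimension $1$, so they have at worst quotient singularities. A rational section of an abelian scheme over such a variety is a morphism, by Weil's extension theorem \cite[\S4.4]{BLR} applied on local smooth covers. Hence $\chi$ extends to a morphism $\tY_A\times\tY_{A^\perp}\to P$, in families over $\cU^0$.

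We denote its image by $S_A$. The $S_A$ are irreducible, and they are the fibers of a closed irreducible subvariety $\cS\subset P$. A general point of $\cS$ lies on a section $u_{\lambda_v-\lambda_\phi}$ with $\lambda_v\cdot\lambda_\phi=0$. By Corollary \ref{two}(b), we have
$$S_A\subset\Sing(\Theta_A)\qquad\hbox{for all $A$.}$$

\begin{prop}\label{inS}
Let $\lambda$ be an odd Hodge vector at $Q'\in\cU^0$. If $\lambda$ is the sum of two Hodge vectors of norm $\frac52$, or if $\lambda^2=3$, then $u_\lambda$ lies in $\cS$.
\end{prop}

\begin{proof}
In the first case, we may move $Q'$ in its orbit, by continuity, so that Lemma \ref{fivehalf}(a) applies. The two summands lie in different classes modulo $\Lambda$. So $\lambda=\lambda_v-\lambda_\phi$ for suitable rulings, and we apply Lemma \ref{deligne}.

In the second case, we use Lemmas \ref{three} and \ref{deligne}. It is enough to show that the class of the cubic scroll $G\cap\P(L)$ lies in $S_{A_Q}$, where $L\subset V_2\wedge V_5$ is general of dimension $5$ and $Q$ is a general form vanishing on $L$.

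Take $w\in V_{10}$ general and set $L'=L\oplus\C w$. The image of $w$ in $\wedge^2(V_5/V_2)$ defines a space $V_4\supset V_2$, and $L'\cap\wedge^2V_4$ has dimension $4$. The quintic surface $G\cap\P(L')$ is the union of the scroll and the quadric surface $G(2,V_4)\cap\P(L')$. If $Q$ is general among the forms vanishing on $L'$, both $Q$ and $Q\vert_{\wedge^2V_4}$ have corank $2$. The class of the scroll is then $Z_x-Z^*_{x^*}$.

It remains to see that the forms $Q+\Pf_e$, for such $(w,Q)$ and $e\in V_2$, are dense among the forms vanishing on $L$. For fixed $w$, the forms $Q$ have normal space $L'^\vee$. Varying $w$ gives the annihilator of the plane $\Ker(Q)$, which is a general plane of $L'$. Varying $e$ gives a $2$-dimensional subspace independent of $Q$, since $e\wedge w\wedge L\ne0$ for $e\ne0$. These two subspaces span $L'^\vee$.
\end{proof}

\subsection{Tangent cones}

\begin{prop}\label{cones}
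The Hessian of the theta function at $\chi(x,x^*)$ is a multiple of $q_{v\otimes\phi}\vert_A$. It is nonzero whenever $\phi(v)\ne0$ and one of the Lagrangians {\rm(\ref{neighbors})} lies in $\cU^0$.
\end{prop}

\begin{proof}
Let $A'=A_{Q'}$ be such a Lagrangian. Set $\lambda=\lambda_v-\lambda_\phi$, $K'_v=K_v(A')$, and $K'_\phi=K_\phi(A')$. On a pencil, the Hessian along $u_\lambda$ is a section of $\Sym^2E(-2)=\Sym^2\cL^\vee$. By Proposition \ref{conormal}, it lies in $\g\otimes\cO_{\P^1}$, which is a subbundle by Lemma \ref{ring}(b). So there is a constant $\xi\in\g$ such that the Hessian is a nonzero multiple of $q_\xi$ at every point of $C(Q')$. The tensor $b_\lambda$ has rank $6$ by Lemma \ref{fivehalf}(b), so $\xi\ne0$ by Corollary \ref{two}(b).

Fix a general $Q=Q'-m^2$, and move $m$ so that $\lambda_v$ and $\lambda_\phi$ remain Hodge at $Q+m^2$. The possible velocities are defined by $b_{\lambda_v}(m,\dot m)=b_{\lambda_\phi}(m,\dot m)=0$. The point $u_\lambda$ remains singular on $\Theta_A$. By (\ref{dnu}), its velocities fill $(K'_v\cap A)\oplus(K'_\phi\cap A)$. This space is thus in the kernel of $q_\xi\vert_A$.

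Now $A=(A'\cap w^\perp)\oplus\C w$, with $w\in\wedge^3V_6$ general. For $a$ in $K'_v$ or $K'_\phi$, we conclude that $\omega(a,w)=0$ implies $\omega(\xi a,w)=0$. In other words, $\xi a\in\C a$.

A nonzero $a=v\wedge\alpha$ in $K'_v$ determines the line $\C v$ and the hyperplane of $V_6/\C v$ defined by $\alpha\wedge\alpha$. Hence $\xi$ preserves both. The forms $\alpha\wedge\alpha$ are an irreducible family. They span $(V_6/\C v)^\vee$, because the kernel of $\Sym^2K'_v\to\wedge^4(V_6/\C v)$ contains no nonzero degenerate tensor (proof of Lemma \ref{fivehalf}(b)), hence has dimension $1$. So $\xi$ is scalar on $V_6/\C v$. It also preserves $\Ker(\phi)$, which is determined by any nonzero vector of $K'_\phi$. Thus $\xi$ is proportional to $v\otimes\phi$ in $\g$. The first statement follows at all points by continuity.
\end{proof}

The quadrics $q_{v\otimes\phi}\vert_A$ describe a subvariety
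$$\Xi_A\isom Y_A\times Y_{A^\perp}\subset\P(N_A),$$
which spans $\P(N_A)$ by (L1). For $A$ general, the proposition shows that $S_A$ has dimension $4$ and is a component of $\Sing(\Theta_A)$.

\begin{lemm}\label{change}
Locally on the intersection of two charts, the two families $(P,\Theta,\cS)$ are isomorphic, by an isomorphism that acts on the tangent space $A$ as a scalar.
\end{lemm}

\begin{proof}
For fixed $A$ and varying $V_5$, the family $(P,\Theta)$ is locally constant by (L3). For $A$ general, transport along a path preserves the component $S_A$. We obtain a connected family of elements of $\GL(A)$ that contains the identity and preserves $N_A$ and $\Xi_A$.

The variety $\Xi_A$ is of general type, so a connected linear group acts trivially on it. Our family therefore acts on $N_A$ by scalars. As $N_A$ has no base points on $\P(A)$, the family consists of scalars. The result follows for all $A$ by continuity.
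\end{proof}

From now on, we change charts freely.

\begin{prop}\label{allA}
Let $A$ be any point of $\LG^0$. If $\dim K_v(A)=\dim K_\phi(A)=2$ and $\phi(v)\ne0$, the Hessian at $\chi(x,x^*)$ is nonzero. In particular, $S_A$ has dimension $4$, and $\Xi_A$ is the closure of the set of tangent cones at its general points.
\end{prop}

\begin{proof}
Fix $v$ and $\phi$. Let $B_k\subset\LG$ be the locus where $K_v$ and $K_\phi$ both have dimension $k$. It is homogeneous under $\GL(v\wedge\wedge^2V_6)$. Suppose that the Hessian vanishes somewhere on $B_2\cap\LG^0$, for some choice of rulings. By Proposition \ref{cones}, it then vanishes along an irreducible hypersurface $B\subset B_2$.

Consider the smooth variety of pairs $(Q',m)$ with $Q'\in B_3$ and $Q'-m^2\in B_2\cap\cU^0$, together with rulings for $Q'$. On it, the zero locus of the Hessian is a divisor. This divisor misses the fibers over $Q'\in\cU^0$, so it is a union of fibers.

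Apply this to a general $A\in B$ and to the Lagrangians (\ref{neighbors}).\footnote{\label{common}If $A\in\LG^0$ and $A\cap A'$ is a hyperplane, then $A$ and $A'$ lie in a common chart. Indeed, $\P(A')\cap G(3,V_6)$ is finite, so $A'$ is transverse to a general $\wedge^3V_5$ by \cite[Proposition 2.3]{OG}.} We find that $T_{B,A}$ contains $K^\perp\cdot A^\vee$. In particular, $B$ is tangent to the fibers of the two maps $A\mapsto K_v(A)$ and $A\mapsto K_\phi(A)$. It is therefore a union of fibers of each map. But the stabilizers of $K_v(A)$ and $K_\phi(A)$ are distinct maximal parabolic subgroups, which generate the whole group. So $B=B_2$, a contradiction.
\end{proof}

\section{The singular locus of the theta divisor}\label{secsing}

We denote by $\Theta^{\rm sing}\subset\Theta$ the union of the singular loci of the fibers.

\subsection{Limits of normal functions}\label{limits}
Let $\cG$ be the closure of the graph of the fiberwise Gauss map of $\Theta$. Its points are triples $(A,z,\ell)$, with $z\in\Theta_A$ and $\ell\in\P(A^\vee)$. It is irreducible of dimension $64$, and the inverse image of $\Theta^{\rm sing}$ is the support of a Cartier divisor. Let $L_\ell\subset\LG$ be the line of Lagrangians that contain $\Ker(\ell)$.

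Let $\cY$ be the closure of the set of quadruples
$$(A_{Q'-m^2},\,u_\lambda(m),\,[m],\,A_{Q'}),$$
where $\lambda$ is a Hodge vector of norm $5$ at $Q'\in\cU^0$. In this closure, the last entry may be any point of $\LG$. The variety $\cY$ is irreducible of dimension $54+10=64$. By Corollary \ref{two}(a), it is contained in $\cG\times\LG$.

Let $H\subset\LG$ be the closure of the hypersurface where such a $\lambda$ exists. A general point of $\cY$ has $A\notin H$, since $b_\lambda\ne0$. Its last entry lies in the finite set $L_\ell\cap H$. So the proper map $\cY\to\cG$ is generically finite, hence {\em surjective}. Moreover, $\cY$ is a component of the variety defined by $A'\in L_\ell\cap H$, which does not depend on the chart. Since the charts form a connected family, $\cY$ does not depend on the chart either.

\begin{prop}\label{propagation}
Let $(A,z,\ell,A')$ be a point of $\cY$ with $z\in\Sing(\Theta_A)$. If $A'=A$, then $z$ is an even characteristic.

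If $A'\ne A$, choose a chart containing $A$ and $A'=A_{Q'}$. There is an algebraic section $u$ of $P$ over $C(Q')$ that passes through $z$ and lies in $\Theta^{\rm sing}$. It is a limit of sections $u_\lambda$, for Hodge vectors $\lambda$ of norm $5$. If $A'\in\LG^0$, then $u$ lies in $\cS$.
\end{prop}

\begin{proof}
The chart exists by footnote \ref{common}. Our point is the limit, as $s\to0$, of the points defined by an algebraic family $(Q'_s,\lambda_s,m_s)$ over a smooth curve. We may assume that for $s\ne0$, we are in case (a) of Corollary \ref{two}. By Weil's theorem, the sections $u_{\lambda_s}$ extend over the smooth variety $\{(s,m)\mid m\in C(Q'_s)\}$. Let $u$ be the restriction to $s=0$. We have $z=u(m_0)$, where $m_0=\lim m_s$.

If $A'\in\LG^0$, then $u=u_\lambda$ for a Hodge vector $\lambda$ of norm $5$ at $Q'$. If moreover $A'=A$, then $z=p(\lambda)$ is even.

Assume $m_0\ne0$. Where $m\ne0$, the gradient is $f(s,m)\,m$, and $f$ has no zeros for $s\ne0$. Its zero locus is a nonempty divisor, so it is the whole fiber $s=0$. The last statement follows from Corollary \ref{two} and Proposition \ref{inS}.
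\end{proof}

\subsection{Limits at the boundary}

\begin{prop}\label{boundary}
In Proposition \ref{propagation}, assume that $Q'$ is mild and that its Hodge vectors span a space of dimension at most $2$. Then $u$ lies in $\cS$.
\end{prop}

\begin{proof}
After a base change, the curve $Q'_s$ lifts to $\widetilde\cU$, and $\lambda=\lambda_s$ is a Hodge vector at $Q'$. Let $\delta$ be a vanishing cycle of $M_{Q'}$, with sign chosen so that $\lambda\cdot\delta\ge0$. Since $\lambda^2\delta^2=10$, we have $\lambda\cdot\delta\le3$. The value $3$ is excluded by Proposition \ref{subm}, because $\lambda-\delta$ would have norm $1$.

If the root system has rank $2$, then $\lambda$ lies in its weight lattice. For $A_2$, there are no weights of norm $5$. For $A_1^2$, the weights of norm $5$ have product $3$ with some root. Hence $X_{Q'}$ has exactly one node.

\smallskip\noindent{\it Case 1: $\lambda\cdot\delta=2$.}
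The Hodge vector $\mu=\lambda-\delta$ has norm $3$, and $u_\lambda=u_\mu+\nu_\delta$. For $m\in C(Q')$, the fivefold $X_m$ misses the node of $M_{Q'}$. As in the proof of Proposition \ref{subm}, the integrals (\ref{nu}) then extend holomorphically to $\widetilde\cU$, and $\nu_\delta=O(\sqrt d)$. So $u$ is also the value of $u_\mu$ at $Q'$.

The Hodge locus of $\mu$ is a hypersurface different from the discriminant. Approaching $Q'$ along it, we see from Proposition \ref{inS} that $u$ lies in $\cS$.

\smallskip\noindent{\it Case 2: $\lambda\cdot\delta\le1$.}
We show that this case does not occur. Fix a general $m$, and restrict to the points $tm$, with $t$ in a small disk. For small $s\ne0$, there are two singular fivefolds, at points $t_1$ and $t_2=-t_1$ that tend to $0$ with $s$. Their thimbles have the same boundary, and their difference is $\pm\delta$.

In the coordinates of \S\ref{torsor}, the section $u_\lambda$ has a holomorphic lift near each $t_i$. So any lift over the disk has the form
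$$z_s(t)=\frac{k_1\log(t-t_1)+k_2\log(t-t_2)}{2\pi i}\,\eps_1+\hbox{holomorphic},\qquad k_1,k_2\in\Z.$$
Its double has monodromy $(2k_i-1)\eps_1$ around $t_i$. By the Picard--Lefschetz formula, $|k_1-k_2|=\lambda\cdot\delta$. Adding a multiple of $\tau\eps_1$, we may assume $k_1=\lambda\cdot\delta$ and $k_2=0$, up to exchanging the indices. We choose the lifts continuously along a ray $s\to0$. They converge on the boundary circle, so their holomorphic parts are bounded.

Both $e^{2\pi iz_{s,1}}$ and $e^{2\pi i(\tau_{11}-z_{s,1})}$ are now holomorphic on the disk. The series (\ref{local}) is a power series in these two functions. Hence the gradient of $\vartheta$ at $z_s(t)$ is holomorphic on the disk. In the frame $\alpha_n$, it is $f_s(t)\,tm$. Since $u$ lies in $\Theta^{\rm sing}$, the functions $f_s$ tend to $0$ on the boundary circle. By the maximum principle, $f_s(0)\to0$.

The point $z_s(0)$ is a lift of $p=p(\lambda)$, of the form $\frac12k_1\tau_{11}\eps_1$ plus a bounded term. So $\vartheta(z_s(0))$ is the normalized thetanull $\theta_p$, up to a unit on $\widetilde\cU$. By (\ref{origin}), the function $\theta_p/\Psi_\lambda$ vanishes at $Q'$. By Theorem \ref{product} and Lemma \ref{char}, we can write $\lambda=\lambda'+\lambda''$, with nonzero orthogonal Hodge vectors $\lambda',\lambda''\in\Lambda^\vee$. By Proposition \ref{subm}, their norms are $(\frac52,\frac52)$ or $(2,3)$, up to order.

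By our hypothesis, $\delta$ lies in their span. The integers $i=\delta\cdot\lambda'$ and $j=\delta\cdot\lambda''$ therefore satisfy
$$\frac{i^2}{\lambda'^2}+\frac{j^2}{\lambda''^2}=2.$$
For norms $(\frac52,\frac52)$, we may assume $i=\pm2$. Then $\lambda'\mp\delta$ has norm $\frac12$, which is excluded. For norms $(2,3)$, we get $(i,j)=(\pm2,0)$, which contradicts $0\le\lambda\cdot\delta\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{sing}}
Let $\cZ$ be an irreducible component of $\Theta^{\rm sing}$ that does not consist of even characteristics. We prove $\cZ=\cS$. We use the Lang--N\'eron theorem: the algebraic sections of $P$ over $C(Q')$ form countably many orbits under the fixed part of the family of intermediate Jacobians over $C(Q')$.

\smallskip\noindent{\it Step 1. If $\cZ$ dominates $\cU^0$, then $\cZ=\cS$.}

Choose a component $\cE$ of the inverse image of $\Theta^{\rm sing}$ in $\cY$ that dominates $\cZ$. It has dimension $63$. Let $(A,z,\ell,A')$ be a very general point of $\cE$. Then $A'\ne A$, and $J_A$ is simple.

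The family of intermediate Jacobians over $C(Q')$ is not isotrivial. Otherwise, Proposition \ref{conormal} would give $\ell\cdot A^\vee\subset N_A$, and $\ell$ would be in the socle of $R$. So its fixed part is zero. By Proposition \ref{propagation}, there are only countably many $z$ for given $(A,A')$. The pairs $(A,A')$ therefore depend on $63$ parameters, and $A'$ depends on at least $53$.

Thus $A'$ is very general in a subvariety of $\LG$ of codimension at most $2$. Either it lies in $\LG^0$, or it is mild (\S\ref{charts}). Its Hodge vectors span a space of dimension at most $2$, by Proposition \ref{subm}. Propositions \ref{propagation} and \ref{boundary} give $z\in S_A$.

\smallskip\noindent{\it Step 2. The component $\cZ$ dominates $\cU^0$.}

Suppose that its image is a proper subvariety $B$. Take $A\in B$ general, and let $Z$ be a component of the fiber $\cZ_A$. A general point of $Z$ lies on no other component of $\Theta^{\rm sing}$. In particular, it is not in $S_A$.

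Choose a curve through $A$ that is not contained in $B$. The limit of the Gauss graphs along this curve is a union of conormal varieties \cite[\S2]{CK}. It contains the conormal variety of $Z$, because the exceptional divisor of the Gauss graph over the curve has a component that dominates $Z$. So this conormal variety lies in $\cG$.

For a general point $(z,\ell)$ of it, Proposition \ref{propagation} gives $A'\in L_\ell\moins\{A\}$ and a section $u$ through $z$. This section lies in $\cZ$ and not in $\cS$. Therefore
$$A'\in L_\ell\cap\Sigma\qquad\hbox{and}\qquad\ell\cdot A^\vee\subset T_{B,A}.$$
Let $W\subset A^\vee$ be the span of these $\ell$. It is a proper subspace, since $B\ne\cU^0$. Its annihilator is the intersection of the tangent spaces of $Z$. This is the tangent space to the identity component $J_1$ of the stabilizer of $Z$. Hence $0\ne J_1\ne J_A$. Let $W'\subset A^\vee$ be the annihilator of the tangent space to the complementary abelian subvariety. We have $A^\vee=W\oplus W'$.

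The conormal variety of $Z$ is stable under $J_1$. So we can apply the above to $(z+z_1,\ell)$, for $z_1$ in a dense open subset of $J_1$. The set $L_\ell\cap\Sigma$ is finite. By the Lang--N\'eron theorem, $J_1$ is contained in the fixed part over $C(Q')$ for one of its points. By Proposition \ref{conormal}, we get $\Phi(\ell\,W'\cdot\Sym^2A^\vee)=0$, that is, $\ell\,W'\subset N_A$. Hence $W\cdot W'\subset N_A$.

Since $N_A$ is the kernel of the pairing defined by $\Phi$, it follows that
$$N_A=(N_A\cap\Sym^2W)\oplus W\cdot W'\oplus(N_A\cap\Sym^2W').$$
The maximal ideal of $R$ is then the direct sum of the nonzero ideals generated by $W$ and by $W'$. Each of them meets the socle. This contradicts Lemma \ref{ring}(a).

\smallskip
We have shown that $\Sing(\Theta_A)\moins S_A$ consists of even characteristics, for every $A\in\LG^0$. By Theorem \ref{product}, each of them is $p(\lambda)$ for a Hodge vector $\lambda$ of norm $5$; in particular, there are none for $A$ general. By Proposition \ref{inS}, we are in case (a) of Corollary \ref{two}, so they are ordinary double points. The statements on $S=S_A$ follow from Proposition \ref{allA} and the fact that $\Xi_A$ spans $\P(N_A)$. By (L3), this proves Theorem \ref{sing}.\qed

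\section{The period map}

\subsection{Reconstruction}

\begin{prop}\label{rec}
The map $\bar\wp$ is injective.
\end{prop}

\begin{proof}
By Theorem \ref{sing} and Proposition \ref{allA}, an isomorphism $J_A\isom J_{A'}$ of principally polarized abelian varieties induces a linear isomorphism $A\isom A'$ that carries $\Xi_A$ to $\Xi_{A'}$.

By (L1), every line bundle on $\Xi_A\isom Y_A\times Y_{A^\perp}$ is an exterior product. So the fibers of the two projections of $\Xi_{A'}$ correspond to products of subvarieties of $Y_A$ and $Y_{A^\perp}$. A regular normal surface with ample canonical class is not a product of two curves. Hence the two product structures agree, up to the order of the factors.

Replacing $A'$ by its dual if necessary, we may assume that $Y_A\times\{\phi\}$ goes to $Y_{A'}\times\{\phi'\}$, with $\phi$ and $\phi'$ general. By (L1) and (L2), the base locus of the quadrics in $Y_A\times\{\phi\}$ is a cone over the threefold defined by $(A,\phi)$. This threefold is therefore isomorphic to the one defined by $(A',\phi')$. So $A$ and $A'$ define the same point of $\bM$.
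\end{proof}

\subsection{The image}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A\in\LG^0$ and let $\tau_0$ be a period matrix of $J_A$. Let $\cN$ be the germ at $\tau_0$ of the inverse image of $\cN_4$ in the Siegel space. By (L4) and Theorem \ref{sing}, the local period image is a smooth $20$-dimensional germ contained in $\cN$. We show that it is equal to $\cN$.

Choose points $z_1,\dots,z_{35}$ of $S_A$ at which the Hessians have rank $6$ and are linearly independent. Near $(z_i,\tau_0)$, six suitable partial derivatives of the theta function define a manifold $C_i$. It is smooth of relative dimension $4$ over the Siegel space, and it contains all nearby singular points of theta divisors. Choose a section $z_i(\tau)$ of $C_i$ through $z_i$.

Let $\cN'$ be an irreducible component of $\cN$. The relative singular locus over $\cN'$ has an irreducible component that maps onto $\cN'$ with fibers of dimension at least $4$ at each point. By Theorem \ref{sing}, its fiber at $\tau_0$ is $S_A$. For dimension reasons, it contains the restriction of each $C_i$ to $\cN'$. So the $35$ functions $\theta(z_i(\tau),\tau)$ vanish on $\cN$.

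By the heat equation, the differentials of these functions at $\tau_0$ are the chosen Hessians. They therefore define a smooth germ of dimension $55-35=20$. This proves our assertion.

The image of $\bar\wp$ is thus open in $\cN_4$ for the classical topology. It is constructible, hence Zariski open. It is normal, being locally a finite quotient of a manifold. By Proposition \ref{rec} and Zariski's Main Theorem, $\bar\wp$ is an isomorphism onto it.
\end{proof}

By (L2), the fiber of $\wp$ over $J_A$ is the union of the quotients of $Y_{A^\perp}$ and $Y_A$ by the finite stabilizer of $A$. These two surfaces coincide if $r$ fixes $[A]$, and are disjoint otherwise.

\subsection{Quartic double solids}

\begin{proof}[Proof of Corollary \ref{tyurin}]
The theta divisor of a general quartic double solid has a singular locus of dimension $5$ \cite{V}, \cite[th.~(8.1)]{D}. By semicontinuity, the dimension is at least $5$ for every limit of such intermediate Jacobians. By Theorem \ref{sing}, $J(X)$ is not such a limit.

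Prym varieties of dimension $10$ form an irreducible $30$-dimensional subset of $\cN_4$ \cite{Be}. Its closure cannot meet a $20$-dimensional open subset of $\cN_4$, so it does not contain $J(X)$.

Finally, since $\dim\Sing(\Theta)=4$, the variety $J(X)$ is indecomposable and is not the Jacobian of a curve. Suppose that $X$ is birational to a smooth quartic double solid $Y$. By the Clemens--Griffiths theorem \cite{CG}, $J(X)$ is a principally polarized factor of $J(Y)$. Both have dimension $10$, so they are isomorphic, which we have just excluded.
\end{proof}

\begin{thebibliography}{DIM2}

\bibitem[AM]{AM} A. Andreotti, A. Mayer, On period relations for abelian integrals on algebraic curves, {\it Ann. Scuola Norm. Sup. Pisa} {\bf21} (1967).

\bibitem[BP]{BP} A. Bayer, A. Perry, Kuznetsov's Fano threefold conjecture via K3 categories and enhanced group actions, {\it J. Reine Angew. Math.} {\bf800} (2023).

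\bibitem[Be]{Be} A. Bertram, An existence theorem for Prym special divisors, {\it Invent. Math.} {\bf90} (1987).

\bibitem[Bo]{Bo} R. Borcherds, The Gross--Kohnen--Zagier theorem in higher dimensions, {\it Duke Math. J.} {\bf97} (1999).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem[CDK]{CDK} E. Cattani, P. Deligne, A. Kaplan, On the locus of Hodge classes, {\it J. Amer. Math. Soc.} {\bf8} (1995).

\bibitem[CG]{CG} H. Clemens, P. Griffiths, The intermediate Jacobian of the cubic threefold, {\it Ann. of Math.} {\bf95} (1972).

\bibitem[CK]{CK} G. Codogni, T. Kr\"amer, Semicontinuity of Gauss maps and the Schottky problem, {\it Math. Ann.} {\bf382} (2022).

\bibitem[DGO]{DGO} E. Davis, A. Geramita, F. Orecchia, Gorenstein algebras and the Cayley--Bacharach theorem, {\it Proc. Amer. Math. Soc.} {\bf93} (1985).

\bibitem[D]{D} O. Debarre, Sur le th\'eor\`eme de Torelli pour les solides doubles quartiques, {\it Compositio Math.} {\bf73} (1990).

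\bibitem[DIM1]{DIM1} O. Debarre, A. Iliev, L. Manivel, On the period map for prime Fano threefolds of degree 10, {\it J. Algebraic Geom.} {\bf21} (2012). We use the numbering of the arXiv version of December 2008.

\bibitem[DIM2]{DIM2} O. Debarre, A. Iliev, L. Manivel, On nodal prime Fano threefolds of degree 10, {\it Sci. China Math.} {\bf54} (2011); arXiv:1004.4724.

\bibitem[DK1]{DK1} O. Debarre, A. Kuznetsov, Gushel--Mukai varieties: classification and birationalities, {\it Algebr. Geom.} {\bf5} (2018).

\bibitem[DK2]{DK2} O. Debarre, A. Kuznetsov, Gushel--Mukai varieties: linear spaces and periods, {\it Kyoto J. Math.} {\bf59} (2019).

\bibitem[DK3]{DK3} O. Debarre, A. Kuznetsov, Double covers of quadratic degeneracy and Lagrangian intersection loci, {\it Math. Ann.} {\bf378} (2020).

\bibitem[DK4]{DK4} O. Debarre, A. Kuznetsov, Gushel--Mukai varieties: moduli, {\it Internat. J. Math.} {\bf31} (2020).

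\bibitem[DK5]{DK5} O. Debarre, A. Kuznetsov, Gushel--Mukai varieties: intermediate Jacobians, {\it \'Epijournal G\'eom. Alg\'ebrique} {\bf4} (2020), Art. 19.

\bibitem[HS]{HS} M. Hopkins, I. Singer, Quadratic functions in geometry, topology, and M-theory, {\it J. Differential Geom.} {\bf70} (2005).

\bibitem[IKKR]{IKKR} A. Iliev, G. Kapustka, M. Kapustka, K. Ranestad, EPW cubes, {\it J. Reine Angew. Math.} {\bf748} (2019).

\bibitem[JLLZ]{JLLZ} A. Jacovskis, X. Lin, Z. Liu, S. Zhang, Categorical Torelli theorems for Gushel--Mukai threefolds, {\it J. Lond. Math. Soc.} {\bf109} (2024).

\bibitem[LZ]{LZ} Z. Li, L. Zhang, Modular forms and special cubic fourfolds, {\it Adv. Math.} {\bf245} (2013).

\bibitem[MP]{MP} D. Maulik, R. Pandharipande, Gromov--Witten theory and Noether--Lefschetz theory, in {\it A celebration of algebraic geometry}, Clay Math. Proc. {\bf18}, 2013.

\bibitem[Mu]{Mu} D. Mumford, On the Kodaira dimension of the Siegel modular variety, in Lecture Notes in Math. {\bf997}, Springer, 1983.

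\bibitem[OG]{OG} K. O'Grady, Periods of double EPW-sextics, {\it Math. Z.} {\bf280} (2015); arXiv:1203.6495.

\bibitem[Sa]{Sa} M. Saito, Admissible normal functions, {\it J. Algebraic Geom.} {\bf5} (1996).

\bibitem[Ty]{Ty} A. Tyurin, The middle Jacobian of three-dimensional varieties, {\it J. Soviet Math.} {\bf13} (1980).

\bibitem[V]{V} C. Voisin, Sur la jacobienne interm\'ediaire du double solide d'indice deux, {\it Duke Math. J.} {\bf57} (1988).

\bibitem[Wi]{Wi} E. Witten, Five-brane effective action in M-theory, {\it J. Geom. Phys.} {\bf22} (1997).

\bibitem[Zh]{Zh} S. Zhang, Bridgeland moduli spaces for Gushel--Mukai threefolds and Kuznetsov's Fano threefold conjecture, arXiv:2012.12193.

\bibitem[Zu]{Zu} S. Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, {\it Ann. of Math.} {\bf109} (1979).

\end{thebibliography}
\end{document}
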